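\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Mg}{M_g}
\newcommand{\Mgbar}{\overline{M}_g}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title{Complete families of curves of bounded gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete subvariety of the moduli space of smooth curves
whose members have gonality at most $d$ has dimension at most $2d-4$,
whatever the genus. More generally, we determine the largest dimension of a
complete family of linear series of given rank and degree on smooth curves of
genus at least two. Diaz's bound $g-2$ is a special case. We also give a
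version for stable curves and a vanishing theorem in the Chow rings of Hurwitz
spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note bounds the number of moduli of a complete family of smooth curves in
terms of the gonality of its members. Diaz proved that a complete subvariety
of the moduli space $\Mg$ has dimension at most $g-2$. In the hyperelliptic
locus the bound drops to $0$ for every $g$, and one may ask what happens in the
loci of curves of gonality at most $d$ which lie between these two extremes.
For $d\geq 4$ we know of no earlier bound which is independent of the genus.
We show that $2d-4$ is such a bound.

The natural statement concerns curves together with their linear series. If
$Z\subset \Mg$ is complete and its general member $C$ carries a $g^r_d$, then
\begin{equation}\label{maineq}
 \dim Z+\dim G^r_d(C)\leq (r+1)(d-r)-2r.
\end{equation}
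The right hand side is optimal for every $r$ and $d$. For $r=1$ it equals
$2d-4$, and inserting the Brill--Noether number on the left gives back Diaz's
theorem. We do not prove that $\dim Z$ alone can reach $2d-4$ when $d\geq 3$.
For $d=3$ and $g=4$ this is the open problem of finding a complete surface in
$M_4$. We do show that the vanishing of powers of an ample class cannot give a
better bound.

Section~\ref{backgroundsec} fixes notation and reviews earlier work. In
Section~\ref{configsec} we show that a complete family of point configurations
on the projective line contains a member with two large clusters. The argument
builds on ideas of Diaz \cite{diaz} and Looijenga \cite{looijenga}. In
Section~\ref{pencilsec} we apply it to the branch points of a pencil, allowing
the curves to degenerate mildly. Section~\ref{smoothsec} contains the proof of
\eqref{maineq} and its consequences, and Section~\ref{chowsec} deals with Chow
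rings.

The principal statements are Theorems~\ref{stablethm} and~\ref{mainthm} and
Corollary~\ref{gonalitycor}. A table in Section~\ref{tablesec} compares them
with the earlier bounds.

\section{Background}
\label{backgroundsec}

All varieties are complex and irreducible, Chow groups have rational
coefficients, and $g\geq 2$.

\subsection{Complete families of curves}
Let $\Mg\subset\Mgbar$ be the coarse moduli spaces of smooth and of stable
curves of genus $g$.

\begin{thm}[Diaz \cite{diaz}]\label{diazthm}
 A complete subvariety of $\Mg$ has dimension at most $g-2$.
\end{thm}

We will recover this theorem rather than assume it. Complete curves exist in
$\Mg$ for all $g\geq 3$, because the boundary of the Satake compactification
has codimension two. The known constructions of higher dimensional examples
reach a dimension which is logarithmic in $g$, see \cite{zaal} and
\cite{choi}, and the maximal dimension is unknown for every $g\geq 4$, see
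\cite{grushevskyritzenthaler}.

Theorem~\ref{diazthm} has the following refinement, which we need only in
Section~\ref{chowsec}.

\begin{thm}[Looijenga \cite{looijenga}, Faber \cite{faber}]\label{soclethm}
 The tautological classes on $\Mg$ vanish in degrees above $g-2$, and in degree
 $g-2$ they are multiples of the class of the hyperelliptic locus. The class
 $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\Mgbar$, and
 $\kappa_{g-2}\lambda_g\lambda_{g-1}$ has nonzero degree.
\end{thm}

The vanishing was extended by Ionel \cite{ionel} and by Graber and Vakil
\cite{grabervakil}. The latter deduce that a complete family of stable curves,
each with at most $s$ components of genus zero, has at most $g-1+s$ moduli. All
of these results are proved using covers of $\PP^1$ whose degree grows with the
genus, and they do not take the gonality into account.

For covers of degree $3$, Canning and Larson \cite{canninglarson}, following
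Patel and Vakil \cite{patelvakil}, computed the Chow ring of the Hurwitz space.
It vanishes above degree $2$. Hence a complete family of curves of gonality
exactly $3$ has at most $2$ moduli. If hyperelliptic members are allowed there
are only finitely many of them, and a hyperplane section gives the bound $3$.
For covers of degree $4$ and $5$ the same paper shows that the tautological
ring is nonzero in any given degree once $g$ is large, so this reasoning does
not continue.

\subsection{Linear series}
A $g^r_d$ on a smooth curve $C$ is a line bundle $L$ of degree $d$ together
with a subspace $V\subset H^0(L)$ of dimension $r+1$. We always take $r\geq 1$
and we allow base points. These objects form a projective scheme $G^r_d(C)$. A
$g^1_d$ is a \emph{pencil}, and the \emph{gonality} of $C$ is the least degree
of a pencil on $C$. If $2d-g-2\geq 0$, then $G^1_d(C)$ is nonempty and
\begin{equation}\label{existeq}
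 \dim G^1_d(C)\geq 2d-g-2,
\end{equation}
see Chapter V of \cite{acgh}. For a family of smooth curves with a section, the
schemes $G^r_d$ fit into a projective scheme over the base which carries a
universal family, see Chapter XXI of \cite{acg}.

The branch divisor of a finite map $f:C\to\PP^1$ of degree $e$ is denoted by
$\Br(f)$. It has degree $2g(C)-2+2e$, and its multiplicity at $z$ is
$e-\#f^{-1}(z)$.

\subsection{Point configurations on the projective line}
Let $b\geq 3$ and let $x=(x_1,\ldots,x_b)\in(\PP^1)^b$. The \emph{multiplicity}
$m_z(x)$ of a point $z\in\PP^1$ is the number of indices $i$ with $x_i=z$. The
configuration $x$ is \emph{stable} if all multiplicities are less than $b/2$. A
stable configuration contains at least three distinct points.

Let $Q_b$ be the geometric invariant theory quotient of $(\PP^1)^b$ by
$\mathrm{PGL}_2$, linearized by the tensor product of the $b$ tangent bundles.
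It is a projective variety, and it has an open subset $Q_b^s$ whose points are
the orbits of stable configurations, see Chapter 3 of \cite{git}. The group
acts freely on stable configurations. Thus there is a universal $\PP^1$-bundle
over $Q_b^s$, with sections $x_1,\ldots,x_b$. We write $T_i$ for the pullback
of the relative tangent bundle along $x_i$. The linearization descends to
\begin{equation*}
 N=T_1\otimes\cdots\otimes T_b,
\end{equation*}
which is therefore ample on $Q_b^s$.

We shall use the following observation. Two disjoint sections present a
$\PP^1$-bundle as $\PP(L\oplus L')$, and the relative tangent bundles along
them are $\mathrm{Hom}(L,L')$ and $\mathrm{Hom}(L',L)$. Hence \emph{the tangent
bundles along disjoint sections are dual to each other}.

\section{Complete families of point configurations}
\label{configsec}

In this section $Y\subset Q_b^s$ is a complete subvariety of dimension $k$ and
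$P\to Y$ is the restriction of the universal bundle. We let $s$ be the largest
value of $m_z(x)+m_w(x)$ for $x\in Y$ and $z\neq w$.

\subsection{Configurations with two marked points}
Let $\Delta\subset P\times_YP$ be the diagonal and put
\begin{equation*}
 A=(P\times_YP)\setminus\Delta.
\end{equation*}
This variety has dimension $k+2$. Its points are triples $(x,z,w)$ consisting
of a configuration in $Y$ and two distinct points of its line. We denote the
relative tangent bundles at the two marked points by $T_z$ and $T_w$. They are
line bundles on all of $P\times_YP$.

Let $A_j\subset A$ be the closed subset where $m_z(x)+m_w(x)\geq j$. We get a
filtration
\begin{equation*}
 A=A_0\supset A_1\supset\cdots\supset A_s\supset A_{s+1}=\emptyset.
\end{equation*}
The idea of filtering by what happens at two points of the line is due to Diaz
\cite{diaz}, and the next lemma is modelled on the main step of
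\cite{looijenga}.

\begin{lem}\label{pushlem}
 Let $L$ be one of the line bundles $N$, $T_z$ and $T_w$.
 \begin{itemize}
  \item[(i)] The bundle $L^{\otimes 2}$ is trivial on $A_j\setminus A_{j+1}$,
  taken with its reduced structure.
  \item[(ii)] If $\alpha\in\CH_*(A)$ is represented by a cycle on $A_j$, then
  $c_1(L)\cap\alpha$ is represented by a cycle on $A_{j+1}$.
 \end{itemize}
\end{lem}

\begin{proof}
 For disjoint subsets $I,J\subset\{1,\ldots,b\}$ with $|I|+|J|=j$, let
 $F_{I,J}\subset P\times_YP$ be the closed set defined by $x_i=z$ for $i\in I$
 and $x_i=w$ for $i\in J$. The stratum $A_j\setminus A_{j+1}$ is the disjoint
 union of its intersections with the sets $F_{I,J}$. Each intersection is thus
 open and closed in the stratum, and we may treat them one at a time.

 On such a piece we have $x_i=z$ exactly when $i\in I$, and $x_i=w$ exactly when
 $i\in J$. By stability there is an index $l\notin I\cup J$. The three sections
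 $z$, $w$ and $x_l$ are pairwise disjoint, so
 \begin{equation*}
  T_z\cong T_l^{-1}\cong T_w\cong T_z^{-1}.
 \end{equation*}
 Moreover, $T_i\cong T_z$ if $i\in I$ and $T_i\cong T_z^{-1}$ otherwise. This
 proves (i).

 For (ii) we may assume that $\alpha=[V]$ with $V\subset A_j$ a closed
 subvariety. If $V\subset A_{j+1}$ there is nothing to prove. Otherwise (i)
 gives a rational section of $L^{\otimes 2}|_V$ whose divisor is supported on
 $V\cap A_{j+1}$.
\end{proof}

Although $A$ is not complete, its last stratum is.

\begin{lem}\label{lastlem}
 The set $A_s$ is closed in $P\times_YP$.
\end{lem}

\begin{proof}
 No configuration in $Y$ has a point of multiplicity at least $s$. Indeed, it
 would also contain a second point, and the two multiplicities would add up to
 more than $s$. Hence the closed sets $F_{I,J}$ with $|I|+|J|=s$ do not meet
 $\Delta$, and their union is $A_s$.
\end{proof}

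\subsection{An intersection number}
Write $\nu$, $\tau_z$ and $\tau_w$ for the first Chern classes of $N$, $T_z$
and $T_w$. We have the excision sequence
\begin{equation*}
 \CH_1(\Delta)\to\CH_1(P\times_YP)\to\CH_1(A)\to 0,
\end{equation*}
see Proposition 1.8 of \cite{fulton}. The bundles $T_z$ and $T_w$ agree on
$\Delta$, so taking the degree against $\tau_z-\tau_w$ kills the image of the
first map. We obtain a linear form
\begin{equation*}
 \ell:\CH_1(A)\to\QQ,\qquad
 \ell([\Gamma])=\deg\left((\tau_z-\tau_w)\cap[\overline{\Gamma}]\right),
\end{equation*}
where $\overline{\Gamma}$ is the closure of the curve $\Gamma$ in
$P\times_YP$.

\begin{thm}\label{clusterthm}
 A complete subvariety $Y\subset Q_b^s$ of dimension $k$ contains a
 configuration $x$ for which there are points $z\neq w$ with
 \begin{equation*}
  m_z(x)+m_w(x)\geq k+2.
 \end{equation*}
\end{thm}

\begin{proof}
 Consider the class $\alpha=\nu^k\tau_w\cap[A]\in\CH_1(A)$. The class
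 $\nu^k\tau_w^2$ has degree zero on $P\times_YP$, since it is pulled back from
 $P$ and $\dim P=k+1$. As $N$ is ample we get
 \begin{equation*}
  \ell(\alpha)=\int_{P\times_YP}\nu^k\tau_w\tau_z=4\int_Y\nu^k>0.
 \end{equation*}
 Applying Lemma~\ref{pushlem}(ii) $k+1$ times, we represent $\alpha$ by a
 one-dimensional cycle on $A_{k+1}$.

 Suppose that $s\leq k+1$. Then this cycle lies on $A_s$. Every closed curve in
 $A_s$ is complete by Lemma~\ref{lastlem}, and $T_z$ and $T_w$ have degree zero
 on it by Lemma~\ref{pushlem}(i). Thus $\ell(\alpha)=0$, a contradiction.
\end{proof}

\section{Pencils and their branch points}
\label{pencilsec}

\subsection{The configuration of a pencil}
Let $C$ be a smooth curve of genus $g$ and put $b=2g-2+2d$. A pencil of degree
$d$ on $C$ amounts to a map $f:C\to\PP^1$ of some degree $e$ with
$2\leq e\leq d$, determined up to $\mathrm{PGL}_2$, together with a base
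divisor $E$ of degree $d-e$. We attach to it the divisor
\begin{equation*}
 B=\Br(f)+2f_*E
\end{equation*}
of degree $b$ on $\PP^1$. Its multiplicities are at most
$(e-1)+2(d-e)\leq 2d-3$, so it is stable if $d\leq g+1$.

Up to isomorphism, only finitely many curves with a pencil of degree $d$ give
the same divisor $B$. Indeed, there are finitely many covers of degree at most
$d$ which are unramified outside $B$, and $E$ is supported on the finite set
$f^{-1}(B)$.

\subsection{Limits of branch divisors}
The divisor $B$ need not vary continuously when a pencil acquires base points.
We will only need a lower bound for its limit. The lemma below is close to the
description of the branch divisor of a stable map by Fantechi and Pandharipande
\cite{fantechipandharipande}, and the choice of coordinates is the one used for
limit linear series \cite{eisenbudharris}. We give a direct proof.

\begin{lem}\label{limitlem}
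 Let $\mathcal{C}\to T$ be a family of stable curves over a smooth pointed
 curve $(T,0)$, smooth over $T\setminus\{0\}$. Let $D$ be the normalization of
 a component of the fibre over $0$. Let $f$ be a rational function on
 $\mathcal{C}$ which restricts to a map $f_t$ of degree $e\geq 1$ on the general
 fibre. After composing $f$ with a M\"obius transformation with coefficients in
 $\mathbb{C}(T)$, it restricts to a nonconstant map $f_0:D\to\PP^1$ of degree
 at most $e$, and
 \begin{equation*}
  \lim_{t\to 0}\Br(f_t)\geq\Br(f_0).
 \end{equation*}
\end{lem}

\begin{proof}
 Let $t\in\mathbb{C}(T)$ be a uniformizer at $0$, and choose local coordinates
 $(u,t)$ on $\mathcal{C}$ at a general point of the given component. There we
 have a Laurent expansion $f=\sum_i a_i(u)t^i$. As $f_t$ is nonconstant, there
 is a least $n$ for which $a_n$ is nonconstant. We replace $f$ by
 $t^{-n}(f-\sum_{i<n}a_it^i)$. Its restriction $f_0$ to $D$ is then
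 nonconstant.

 Let $X$ be the normalization of $\PP^1\times T$ in the function field of
 $\mathcal{C}$. We make a base change whose ramification index at $0$ is
 divisible by the multiplicities of all components of the fibre $X_0$. This
 changes neither $f_0$ nor the limit. The surface $X$ is normal and hence
 Cohen--Macaulay. Therefore $X\to\PP^1\times T$ is finite and flat of degree
 $e$, and $X_0$ is now reduced by Abhyankar's lemma.

 Since $f_0$ is nonconstant, the valuation of the function field defined by $D$
 lies over the valuation defined by $\PP^1\times\{0\}$. Thus $D$ is a component
 of the normalization $X_0'$ of $X_0$, and it maps to $\PP^1$ by $f_0$. In
 particular $\deg f_0\leq e$.

 The discriminant of the trace form of $X\to\PP^1\times T$ is an effective
 Cartier divisor, and its formation commutes with base change. On a general
 fibre it cuts out $\Br(f_t)$. It does not contain $\PP^1\times\{0\}$, because
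 $X_0$ is reduced. The limit in the statement is therefore the discriminant of
 $X_0\to\PP^1$. This equals the branch divisor of $X_0'\to\PP^1$ plus twice the
 divisor on $\PP^1$ given by the lengths of
 $\mathcal{O}_{X_0'}/\mathcal{O}_{X_0}$, so it is at least $\Br(f_0)$.
\end{proof}

\subsection{Families of stable curves}
We can now bound families of pencils. The case of smooth curves is $\delta=0$.

\begin{thm}\label{stablethm}
 Let $\delta\geq 0$ and $d+2\delta\leq g+1$. Let $Z\subset\Mgbar$ be a closed
 subvariety meeting $\Mg$, such that every curve in $Z$ has a component of
 geometric genus at least $g-\delta$. Suppose that the general curve $C$ in $Z$
 carries a pencil of degree $d$, and put $k=\dim Z+\dim G^1_d(C)$. Then
 \begin{equation*}
  k\leq 2d+2\delta-4.
 \end{equation*}
 More precisely, some curve in $Z$ has a component whose normalization has
 genus at least $g-\delta$ and carries a nonconstant function of degree at most
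 $d$ with at most $2d+2\delta-2-k$ distinct zeros and poles in total.
\end{thm}

\begin{proof}
 Choose a variety $S$ with a family of smooth curves having a section, such that
 the moduli map $S\to Z$ is quasi-finite and dominant. The relative scheme of
 pencils of degree $d$ has a component $U$ of dimension $k$. Every isomorphism
 class of a curve with a pencil occurs at only finitely many points of $U$,
 since the curves have finite automorphism groups.

 After shrinking $U$, the maps $f$ and the base divisors $E$ form algebraic
 families, and so do the divisors $B$. After passing to a finite cover of an
 open subset we may also order the points of $B$. This gives a morphism
 \begin{equation*}
  \varphi:U\to Q_b^s,\qquad b=2g-2+2d,
 \end{equation*}
 which has finite fibres by the discussion at the start of this section. The
 closure $Y$ of $\varphi(U)$ in $Q_b$ is thus a complete variety of dimension
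 $k$.

 Let $y\in Y$. There are a smooth pointed curve $(T,0)$ and a morphism
 $T\setminus\{0\}\to U$ whose composition with $\varphi$ tends to $y$. After a
 base change, the family of curves extends to a stable family over $T$. Its
 special fibre belongs to $Z$, so it has a component whose normalization $D$
 has genus $h\geq g-\delta$. Note that $h\geq 1$, as $d\geq 2$ forces
 $2\delta\leq g-1$.

 Choose the coordinate on $\PP^1$ as in Lemma~\ref{limitlem}, and let
 $x\in(\PP^1)^b$ be the limit of the configurations in this coordinate. Let $e$
 be the degree of $f_0:D\to\PP^1$, so that $2\leq e\leq d$. By the lemma,
 \begin{equation}\label{limiteq}
  x_1+\cdots+x_b=\Br(f_0)+R
 \end{equation}
 for an effective divisor $R$ of degree
 \begin{equation*}
  b-(2h-2+2e)\leq 2\delta+2(d-e).
 \end{equation*}
 It follows that every $z\in\PP^1$ satisfies
 \begin{equation*}
  m_z(x)\leq(e-1)+2\delta+2(d-e)\leq 2d+2\delta-3<g+d-1=b/2.
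 \end{equation*}
 Hence $x$ is stable, and its orbit is the point $y$. This shows that
 $Y\subset Q_b^s$.

 By Theorem~\ref{clusterthm} we can choose $y$ and points $z\neq w$ such that
 $m_z(x)+m_w(x)\geq k+2$. Let $n$ be the number of points in
 $f_0^{-1}(\{z,w\})$. Then \eqref{limiteq} gives
 \begin{equation*}
  k+2\leq(2e-n)+2\delta+2(d-e)=2d+2\delta-n.
 \end{equation*}
 Moving $z$ and $w$ to $0$ and $\infty$ we obtain the required function. The
 bound on $k$ follows because $n\geq 2$.
\end{proof}

\section{Complete families of smooth curves}
\label{smoothsec}

Let $Z\subset\Mg$ be complete. We may apply Theorem~\ref{stablethm} with
$\delta=0$ and $d=g+1$. Together with \eqref{existeq} it gives
\begin{equation*}
 \dim Z\leq(2d-4)-(2d-g-2)=g-2,
\end{equation*}
which is Theorem~\ref{diazthm}. To treat pencils of larger degree and series of
higher rank we need two standard dimension counts on a fixed curve.

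\begin{lem}\label{countlem}
 Let $C$ be a smooth curve of genus $g$.
 \begin{itemize}
  \item[(i)] If $d\geq g$, then $\dim G^1_d(C)\leq 2d-g-2$.
  \item[(ii)] If $r\geq 2$ and $G^r_d(C)$ is nonempty, then $d\geq r+2$ and
  \begin{equation*}
   \dim G^r_d(C)\leq\dim G^1_d(C)+(r-1)(d-r-4).
  \end{equation*}
 \end{itemize}
\end{lem}

\begin{proof}
 The space of maps $C\to\PP^1$ of degree $e$ has tangent space
 $H^0(f^*T_{\PP^1})$ at $f$. By the Riemann--Roch and Clifford theorems this
 has dimension at most $\max(2e-g+1,e+1)$. We subtract $3$ for the action of
 $\mathrm{PGL}_2$ and add $d-e$ for the base divisor. The result is
 $\max(d+e-g-2,d-2)$, which is at most $2d-g-2$ when $e\leq d$ and $g\leq d$.
 This proves (i).

 By the same two theorems, a line bundle $L$ of degree $d$ with $h^0(L)\geq 3$
 has $h^0(L)\leq d-1$. In particular $d\geq r+2$ in (ii). Consider the triples
 $(L,W,V)$ where $(L,V)$ is a $g^r_d$ and $W\subset V$ has dimension $2$. They
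 form a space of dimension $\dim G^r_d(C)+2(r-1)$. Its nonempty fibres over
 $G^1_d(C)$ are Grassmannians of $(r-1)$-dimensional subspaces of $H^0(L)/W$,
 so they have dimension at most $(r-1)(d-r-2)$. This proves (ii).
\end{proof}

\begin{thm}\label{mainthm}
 Let $Z\subset\Mg$ be a complete subvariety whose general member $C$ carries a
 $g^r_d$. Then
 \begin{equation*}
  \dim Z+\dim G^r_d(C)\leq(r+1)(d-r)-2r.
 \end{equation*}
 For every $r$ and $d$ such that a $g^r_d$ exists on some curve of genus at
 least two, equality holds for some $g$ and $Z$.
\end{thm}

\begin{proof}
 Let first $r=1$. If $d\leq g+1$, the inequality is Theorem~\ref{stablethm}
 with $\delta=0$. If $d>g+1$, it is the sum of $\dim Z\leq g-2$ and
 Lemma~\ref{countlem}(i). For $r\geq 2$, the case $r=1$ and
 Lemma~\ref{countlem}(ii) bound the left hand side by
 \begin{equation*}
  2d-4+(r-1)(d-r-4)=(r+1)(d-r)-2r.
 \end{equation*}

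 The pairs which occur are $(r,d)=(1,2)$ and those with $d\geq r+2$. Let $Z$ be
 a point of $M_2$. In the first case both sides are zero. In the second, every
 line bundle of degree $d$ on $C$ has $d-1$ independent sections. Hence
 $G^r_d(C)$ is a Grassmann bundle over $\mathrm{Pic}^d(C)$, and its dimension
 is $2+(r+1)(d-r-2)=(r+1)(d-r)-2r$.
\end{proof}

For pencils of any degree $d\geq 3$, equality also holds with a moving curve.
By \eqref{existeq} one may take $Z$ to be any complete curve in $M_3$.

\begin{cor}\label{gonalitycor}
 Let $Z\subset\Mg$ be a complete subvariety with general member $C$.
 \begin{itemize}
  \item[(i)] If $C$ has gonality at most $d$, then $\dim Z\leq 2d-4$.
  \item[(ii)] If $C$ carries a $g^r_n$ with $r\leq g+1$, then
  $\dim Z\leq 2n-3r-1$. In particular, $\dim Z\leq 2n-7$ if $C$ is birational to
  a plane curve of degree $n$.
  \item[(iii)] If $\dim Z=g-2$, then $G^1_d(C)$ is empty when $2d-g-2<0$ and has
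  dimension $2d-g-2$ otherwise. In particular, $C$ has the gonality of a general
  curve of genus $g$.
 \end{itemize}
\end{cor}

\begin{proof}
 Parts (i) and (iii) follow from the case $r=1$ of Theorem~\ref{mainthm} and
 \eqref{existeq}. For (ii), let $L$ be the line bundle of the series. If $E$ is
 an effective divisor of degree $r-1$, then $h^0(L(-E))\geq 2$. Since
 $r-1\leq g$, the bundles $L(-E)$ form a family of dimension $r-1$. Thus
 $\dim Z+r-1\leq 2(n-r+1)-4$.
\end{proof}

\section{Chow rings}
\label{chowsec}

By Theorem~\ref{soclethm}, the number $g-2$ is the top degree of the
tautological ring of $\Mg$. We now give two results in which $2d-4$ plays a
similar role.

\subsection{Hurwitz spaces}
Let $\mathcal{H}_{d,g}$ be the stack of covers of degree $d\geq 2$ of the
projective line by smooth curves of genus $g$, with arbitrary ramification and
taken up to automorphisms of the target. Let $p:\mathcal{P}\to\mathcal{H}_{d,g}$
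be the universal target and let $\tau$ be the first Chern class of its relative
tangent bundle. The ring $\CH^*(\mathcal{P})$ is free over
$\CH^*(\mathcal{H}_{d,g})$ with basis $1,\tau$, and $\tau^2=p^*\gamma$ for a
class $\gamma$ of degree $2$, see Section 2 of \cite{canninglarson}. The
universal branch divisor $\mathcal{B}$ has relative degree $b=2g-2+2d$, so
\begin{equation*}
 2[\mathcal{B}]=p^*\beta+b\tau
\end{equation*}
for a class $\beta$ of degree $1$. In the notation of \cite{canninglarson} we
have $\beta=4a_1$ and $\gamma=-4c_2$.

As pointed out in \cite{patelvakil}, a type of branching which cannot occur
gives a relation in the Chow ring. One such relation suffices for the following
result.

\begin{thm}\label{chowthm}
 Every monomial in $\beta$ and $\gamma$ of degree greater than $2d-4$ vanishes
 in $\CH^*(\mathcal{H}_{d,g})$.
\end{thm}

\begin{proof}
 A branch divisor has multiplicities at most $d-1$. The equation of
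 $\mathcal{B}$ therefore gives a nowhere vanishing section of the bundle of
 relative principal parts of order $d-1$ of $\mathcal{O}(\mathcal{B})$. The top
 Chern class of this bundle is $\prod_{m=0}^{d-1}([\mathcal{B}]-m\tau)$, so
 \begin{equation*}
  F(\beta,\tau)=\prod_{m=0}^{d-1}\left(\beta+(b-2m)\tau\right)
 \end{equation*}
 vanishes on $\mathcal{P}$. Writing
 $F=F_0(\beta,\tau^2)+\tau F_1(\beta,\tau^2)$ we get relations
 $F_0(\beta,\gamma)=0$ and $F_1(\beta,\gamma)=0$, of degrees $d$ and $d-1$.

 All the numbers $b-2m$ are positive, so the polynomials $F(\beta,\tau)$ and
 $F(\beta,-\tau)$ have no common zero except the origin. The same then holds for
 $F_0$ and $F_1$. Hence $\QQ[\beta,\gamma]/(F_0,F_1)$ is a complete
 intersection with Hilbert series
 \begin{equation*}
  \frac{(1-t^{d})(1-t^{d-1})}{(1-t)(1-t^2)},
 \end{equation*}
 which is a polynomial of degree $2d-4$.
\end{proof}

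For $d=3$ this is the relation $a_1^3=0$ of \cite{canninglarson}, where it is
also shown that $a_1^2\neq 0$ for $g\geq 6$.

\subsection{The gonality loci}
Let $M_g^d\subset\Mg$ be the locus of curves of gonality at most $d$. For
$2\leq d\leq g/2+1$ it is a closed irreducible subvariety of dimension
$2g+2d-5$, see \cite{arbarellocornalba}. If the $j$th power of an ample class
vanishes on a variety, then all complete subvarieties have dimension less than
$j$. The next result shows that Corollary~\ref{gonalitycor}(i) cannot be
improved in this way for any genus.

\begin{prop}
 Let $2\leq d\leq g/2+1$ and let $H$ be an ample line bundle on $M_g^d$. Then
 $c_1(H)^{2d-4}\cap[M_g^d]\neq 0$.
\end{prop}

\begin{proof}
 By Theorem~\ref{soclethm}, integrating $\lambda_g\lambda_{g-1}$ over closures
 in $\Mgbar$ defines a linear form $\epsilon$ on $\CH_{2g-1}(\Mg)$ which does
 not vanish on the hyperelliptic locus $M_g^2$. The Hodge bundle is nef
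 \cite{kollar}, and products of Chern classes of a nef bundle have nonnegative
 degree on every subvariety, see Chapter 8 of \cite{lazarsfeld}. Thus
 $\epsilon$ is nonnegative on effective cycles and positive on $M_g^2$.

 The locus $M_g^2$ has codimension $2d-4$ in $M_g^d$. We cut $M_g^d$ with
 $2d-4$ general sections of a high power of $H$ which vanish on $M_g^2$. This
 represents a positive multiple of $c_1(H)^{2d-4}\cap[M_g^d]$ by an effective
 cycle having $M_g^2$ as a component. The form $\epsilon$ is positive on the
 image of this cycle in $\Mg$.
\end{proof}

\section{Table of bounds}
\label{tablesec}

Table~\ref{boundtable} lists upper bounds for the dimension of a complete
subvariety of $\Mg$ all of whose members satisfy the condition in the first
column. The middle column gives the bound obtained from the results reviewed in
Section~\ref{backgroundsec}. The bound $g-2$ holds in every row.

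\begin{table}[htbp]
\begin{tabular}{l|cc}
 Condition & Earlier bound & Corollary~\ref{gonalitycor} \\
 \hline
 hyperelliptic & $0$ & $0$ \\
 gonality exactly $3$ & $2$ & $2$ \\
 gonality at most $3$ & $3$ & $2$ \\
 gonality at most $4$ & $g-2$ & $4$ \\
 gonality at most $d$ & $g-2$ & $2d-4$ \\
 carries a $g^2_n$ & $g-2$ & $2n-7$
\end{tabular}
\caption{Upper bounds for complete subvarieties of $\Mg$.}
\label{boundtable}
\end{table}

\begin{thebibliography}{ACGH85}

\bibitem[AC81]{arbarellocornalba}
E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre},
Math. Ann. \textbf{256} (1981), 341--362.

\bibitem[ACG11]{acg}
E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic
curves, Vol.~II}, Springer, 2011.

\bibitem[ACGH85]{acgh}
E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of
algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[CL21]{canninglarson}
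S.~Canning and H.~Larson, \emph{Chow rings of low-degree Hurwitz spaces},
arXiv:2110.01059.

\bibitem[Cho23]{choi}
D.~Choi, \emph{Complete subvarieties of $M_{g,n}$ and a lifting problem},
arXiv:2304.08568.

\bibitem[Dia84]{diaz}
S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of
$\mathcal{M}_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

\bibitem[EH86]{eisenbudharris}
D.~Eisenbud and J.~Harris, \emph{Limit linear series: basic theory}, Invent.
Math. \textbf{85} (1986), 337--371.

\bibitem[Fab99]{faber}
C.~Faber, \emph{A conjectural description of the tautological ring of the
moduli space of curves}, Moduli of curves and abelian varieties, Vieweg, 1999,
109--129.

\bibitem[FP02]{fantechipandharipande}
B.~Fantechi and R.~Pandharipande, \emph{Stable maps and branch divisors},
Compositio Math. \textbf{130} (2002), 345--364.

\bibitem[Ful98]{fulton}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

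\bibitem[GR26]{grushevskyritzenthaler}
S.~Grushevsky and C.~Ritzenthaler, \emph{A complete curve of genus 5 in the
moduli space of curves of genus 3 and related questions}, arXiv:2607.13486.

\bibitem[GV05]{grabervakil}
T.~Graber and R.~Vakil, \emph{Relative virtual localization and vanishing of
tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130}
(2005), 1--37.

\bibitem[Ion02]{ionel}
E.~Ionel, \emph{Topological recursive relations in $H^{2g}(\mathcal{M}_{g,n})$},
Invent. Math. \textbf{148} (2002), 627--658.

\bibitem[Kol90]{kollar}
J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom.
\textbf{32} (1990), 235--268.

\bibitem[Laz04]{lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Loo95]{looijenga}
E.~Looijenga, \emph{On the tautological ring of $\mathcal{M}_g$}, Invent. Math.
\textbf{121} (1995), 411--419.

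\bibitem[MFK94]{git}
D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third
ed., Springer, 1994.

\bibitem[PV15]{patelvakil}
A.~Patel and R.~Vakil, \emph{On the Chow ring of the Hurwitz space of degree
three covers of $\mathbf{P}^1$}, arXiv:1505.04323.

\bibitem[Zaa05]{zaal}
C.~Zaal, \emph{Complete subvarieties of moduli spaces of algebraic curves},
Ph.D. thesis, Universiteit van Amsterdam, 2005.

\end{thebibliography}

\end{document}
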